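\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rn}{\mathcal{R}_n}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Cpn}{C_{p^n}}
\newcommand{\Eb}{\overline{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\title{Linear models of Lubin--Tate spectra at all primes}
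\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, at every prime and height, the finite groups of automorphisms of a formal group for which the Lubin--Tate coefficient ring is equivariantly a completed localization of the symmetric algebra on the Dieudonn\'e module. They are the groups that contain no quaternion subgroup. In particular, the linearization conjecture of Hopkins, Hill--Hopkins--Ravenel and Ray holds at all odd primes. For $Q_8$ at heights $4j+2\geq 6$, we show that there is no linear model in any degrees. The positive results come from a new $\Cpn$-equivariant formal group law, which generalizes the one carried by the norms of the Real Brown--Peterson spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
This paper has an algebraic part and a part concerning Lubin--Tate spectra.
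\begin{itemize}
\item \emph{Algebraic results.} For each prime $p$, we construct a formal group law with an action of $\Cpn$ over a symmetric algebra on copies of $\Z_{(p)}[\zeta_{p^n}]$. Its logarithm is given by a recursion. We show that it specializes to a universal deformation at every height divisible by $p^{n-1}(p-1)$.
\item \emph{Results on Lubin--Tate spectra.} We deduce that a finite subgroup of the Morava stabilizer group acts linearly on a suitable set of generators of $\pi_*E(k,\Gamma)$, provided that it contains no quaternion group of automorphisms. We then show that this hypothesis cannot be removed.
\end{itemize}
We first recall the problem and its history, and then give precise statements.

\subsection{Motivation}
Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$, and let $\Gamma$ be a formal group law of finite height $h$ over $k$. The Lubin--Tate spectrum $E=E(k,\Gamma)$ has coefficients
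\[E_*\cong W[\![u_1,\ldots,u_{h-1}]\!][u^{\pm1}],\]
with maximal homogeneous ideal $\m$. The group $\G(k,\Gamma)$ of automorphisms of the pair $(k,\Gamma)$ acts on $E$ by $E_\infty$-ring maps \cite{GH,Rezk}. We write $\bS(k,\Gamma)$ for the subgroup of elements that are the identity on $k$. For a finite subgroup $G\subseteq\G(k,\Gamma)$, the computation of $\pi_*E^{hG}$ begins with $H^*(G;E_*)$, and so requires a usable description of the $G$-ring $E_*$.

There is a natural candidate. Let $M$ be the covariant Dieudonn\'e module of $\Gamma$, that is, its module of $p$-typical curves. It is free of rank $h$ over $W$, and $M/VM=\Lie\Gamma$. Place $M$ in degree $-2$, let $I=(p,VM)\subseteq\Sym_W(M)$, choose $x\in M\smallsetminus VM$, and set $\Delta=\prod_{g\in G}gx$. One asks for a $G$-equivariant isomorphism of graded $W$-algebras
\begin{equation}\label{eq:lin}
\Sym_W(M)[\Delta^{-1}]^\wedge_I\cong E_*.
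\end{equation}
Here and below, completions are taken degreewise. The two sides agree to first order \cite{DH}. The conjecture that finite subgroups act linearly goes back to Hopkins; see the report \cite{Hill} on work of Hill, Hopkins and Ravenel. Belmont and Ray \cite{BR} record it for all primes and all finite subgroups, attributing it to Hill--Hopkins--Ravenel and, independently, to Ray. Their Conjecture~0.3 is \eqref{eq:lin} for $\Cpn$ at height $p^{n-1}(p-1)$.

Linear models are known in the following cases.
\begin{itemize}
\item At $p=2$, Beaudry, Hill, Shi and Zeng \cite[Theorem~1.5]{BHSZ} treat $C_{2^n}$, together with commuting roots of unity and Galois automorphisms, at all heights $2^{n-1}m$. Their generators come from the norms $BP^{(\!(C_{2^n})\!)}$ of \cite{HHR}.
\item At height $p-1$, there is work of Hopkins--Miller (see \cite{Nave}), Gorbounov--Mahowald \cite{GM} and Ray \cite{Ray2}.
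\item For $C_9$ at $p=3$ and height $6$, the model is established in a recent preprint of OpenAI \cite{OAI}, by constructing a trace-zero period.
\end{itemize}
Hill, Hopkins and Ravenel have also announced results on $C_p$ at heights $m(p-1)$ \cite{Hill,Rav}; we know of no published proof of the linear model at these heights for $m>1$ in general. For the status of geometric models at heights $p^{n-1}(p-1)$, see \cite{Ray1}.

The method of \cite{BHSZ} starts from the Real Brown--Peterson spectrum. No odd primary counterpart $BP_{\mu_p}$ with the expected properties is available; see \cite[Question~5]{HSW}. Our approach is to construct its expected coefficient ring and formal group law directly.

\subsection{Main results}
Our main theorem decides when \eqref{eq:lin} holds.

\begin{theorem}\label{thm:main}
Let $k$ be a perfect field of characteristic $p$, let $\Gamma$ be a formal group law of finite height over $k$, and let $G\subseteq\G(k,\Gamma)$ be finite. A $G$-equivariant isomorphism \eqref{eq:lin} exists if and only if $G\cap\bS(k,\Gamma)$ has no subgroup isomorphic to $Q_8$. In particular, it always exists when $p$ is odd.
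\end{theorem}

To turn this into formulas, fix $n\geq1$ and a generator $\gamma$ of $\Cpn$, and set
\[e=p^{n-1}(p-1),\qquad \sigma=\gamma^{p^{n-1}},\qquad T=1+\sigma+\cdots+\sigma^{p-1}.\]
Thus $\Z_{(p)}[\Cpn]/(T)\cong\Z_{(p)}[\zeta_{p^n}]$. Adapting the notation of \cite{BHSZ}, we write $\Cpn\cdot y$ for a list of $e$ variables $y,\gamma y,\ldots,\gamma^{e-1}y$. The action on them is determined by the relation $Ty=0$.

Every finite subgroup of $\bS(k,\Gamma)$ has the form $P\rtimes C$, where $P$ is a $p$-group and $C$ is cyclic of order prime to $p$. Let $\chi\colon C\to W^\times$ be the Teichm\"uller lift of the character of $C$ on $\Lie\Gamma$.

\begin{cor}\label{cor:formulas}
Suppose that $G=\Cpn\rtimes C\subseteq\bS(k,\Gamma)$. Then $h=em$ for some $m$, and there is a $G$-equivariant isomorphism
\[E_*\cong W[\Cpn\cdot y_0,\ldots,\Cpn\cdot y_{m-1}][\Delta^{-1}]^\wedge_I,\qquad |y_i|=-2.\]
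Here $\tau y_i=\chi(\tau)^{p^{-i}}y_i$ for $\tau\in C$, $\Delta=\prod_{g\in\Cpn}gy_0$, and
\[I=(p,\ \Cpn\cdot(\gamma y_0-y_0),\ \Cpn\cdot y_1,\ldots,\Cpn\cdot y_{m-1}).\]
\end{cor}

At odd primes this covers every finite subgroup of $\bS(k,\Gamma)$ of order divisible by $p$. The case $m=1$, $C=1$ is \cite[Conjecture~0.3]{BR}.

The key input is a formal group law over the ring
\[\Rn=\Z_{(p)}[\Cpn\cdot t_1,\Cpn\cdot t_2,\ldots],\qquad |t_i|=2(p^i-1).\]
In Lemma~\ref{lem:witt} we produce universal polynomials $z_j(t)$, homogeneous of degree $p^j$ in $t,\sigma t,\ldots,\sigma^{p-1}t$, with coefficients in $\Z_{(p)}$.

\begin{theorem}\label{thm:fgl}
There are unique elements $\ell_r\in\Rn\otimes\Q$, $r\geq1$, such that $T\ell_r=0$ and
\begin{equation}\label{eq:recursion}
(\gamma-1)\ell_r=t_r+\sum_{j=1}^{r-1}\Big(t_{r-j}^{p^j}\,\ell_j+z_j(t_{r-j})\cdot(\sigma-1)\ell_j\Big).
\end{equation}
The formal group law $\Fc$ with logarithm $X+\sum_{r\geq1}\ell_rX^{p^r}$ is defined over $\Rn$ and carries an action of $\Cpn$. Its conjugates by $1,\gamma,\ldots,\gamma^{e-1}$, with the strict isomorphisms between them, are classified by an isomorphism $\pi_*BP^{\wedge e}\cong\Rn$.
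\end{theorem}

When $p=2$ one can take $z_j=0$, and \eqref{eq:recursion} is the relation used in \cite[Section~3]{BHSZ}, up to the choice of generators. At odd primes the terms $z_j$ are the corrections that make the recursion solvable.

Next, let $m\geq1$ and $h=em$, and define
\[R(k,m)=W[\Cpn\cdot x_1,\ldots,\Cpn\cdot x_m][\Delta^{-1}]^\wedge_\m,\qquad |x_i|=-2,\]
where $\Delta=\prod_{g\in\Cpn}gx_m$ and
\[\m=(p,\ \Cpn\cdot x_1,\ldots,\Cpn\cdot x_{m-1},\ \Cpn\cdot(\gamma x_m-x_m)).\]
The unit $\nu=\prod_{j=0}^{p-1}\sigma^jx_m$ is fixed by $\sigma$. Hence there is a $\Cpn$-equivariant map of graded rings
\begin{equation}\label{eq:special}
\Rn\longrightarrow R(k,m),\qquad t_i\longmapsto\begin{cases}x_i\,\nu^{-p^{i-1}}&i\leq m,\\0&i>m.\end{cases}
\end{equation}
Let $q=p^m-1$. We let $\Aut(k)$ act on $R(k,m)$ through $W$, and we let a $q$th root of unity $\xi\in k^\times[q]$ multiply $\gamma^jx_i$ by the Teichm\"uller lift of $\xi^{p^i}$. This gives an action of
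\[G(k,m)=\Cpn\times(\Aut(k)\ltimes k^\times[q]).\]

\begin{theorem}\label{thm:model}
The image of $\Fc$ under \eqref{eq:special} is a universal deformation of a formal group law $\Gamma_h$ of height $h$ defined over $\F_p$. There is an embedding $G(k,m)\subseteq\G(k,\Gamma_h)$ and a $G(k,m)$-equivariant isomorphism $\pi_*E(k,\Gamma_h)\cong R(k,m)$.
\end{theorem}

This extends \cite[Theorem~1.5]{BHSZ} to all primes. As an application, we obtain the Tate cohomology that underlies the calculations sketched in \cite{Hill}.

\begin{cor}\label{cor:tate}
Let $p$ be odd and let $C_p\subseteq\bS(k,\Gamma)$, so that $h=m(p-1)$. Then
\[\widehat H^*(C_p;E_*)\cong k[\![w_1,\ldots,w_{m-1}]\!][\nu^{\pm1},\beta^{\pm1}]\otimes\Lambda(a_1,\ldots,a_m),\]
where $|w_i|=(0,0)$, $|\nu|=(0,-2p)$, $|\beta|=(2,0)$ and $|a_i|=(1,-2)$.
\end{cor}

Finally, one might hope to accommodate $Q_8$ by using another lattice, or generators in other degrees. Definition~\ref{def:linear} gives a notion of \emph{linear model} that allows both. Above height $2$ this does not help.

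\begin{theorem}\label{thm:Q8}
Let $p=2$ and $Q_8\subseteq\bS(k,\Gamma)$. Let $J\subseteq E_*$ be the ideal generated by $2$ and the elements $gy-y$ for $g\in Q_8$ and $y\in E_*$. The local ring $(E_*/J)_0$ has embedding dimension $(h-2)/2$ and Krull dimension at most $(h-2)/4$. If $h>2$, then $E_*$ has no linear model for $Q_8$.
\end{theorem}

Our results concern coefficient rings. We do not construct a spectrum $BP_{\mu_p}$ or an odd primary analogue of the orientations of \cite{BHSZ}, and we do not give a nonlinear formula for the action of $Q_8$.

\subsection{Summary of the contents}
Section~\ref{sec:actions} collects what we need from Cartier theory and deformation theory. Section~\ref{sec:formulas} proves Theorem~\ref{thm:fgl}, and Section~\ref{sec:def} proves Theorem~\ref{thm:model}. In Section~\ref{sec:finite} we pass to arbitrary finite subgroups, and prove the existence half of Theorem~\ref{thm:main} and the two corollaries. Section~\ref{sec:Q8} treats the quaternion group.

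\section{Curves and group actions}\label{sec:actions}
In this section, we fix notation for curves on a formal group law with a group action and state an integrality criterion. We then recall two facts about Lubin--Tate deformations.

\subsection{Curves}
Let $\Fc$ be a $p$-typical formal group law over a $\Z_{(p)}$-algebra $B$. Let $\Cc(B)$ be its group of $p$-typical curves, with the operators $F$, $V$ and $[r]$ for $r\in B$, and let $c$ be the curve $c(X)=X$. We use the following standard facts, which are natural in $B$ \cite{Haz,Zink}.
\begin{enumerate}
\item Each curve has a unique expansion $\sum_{i\geq0}V^i[r_i]c$. The map $r\mapsto V^j[r]c$ is an additive isomorphism from $B$ to $V^j\Cc(B)/V^{j+1}\Cc(B)$, and $[r]V=V[r^p]$.
\item We have $Fc=\sum_{i\geq0}V^i[v_{i+1}]c$, where the $v_i$ are the images of the Hazewinkel generators.
\item The ring $W(B)$ of Witt vectors acts, with $(w_0,w_1,\ldots)$ acting as $\sum V^i[w_i]F^i$.
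\item If $B$ is torsion-free, a curve $a$ is determined by the sequence $(a_0,a_1,\ldots)$ in $B\otimes\Q$ for which $\log_\Fc a(X)=\sum a_jX^{p^j}$. Addition is termwise, and
\begin{equation}\label{eq:ops}
(Va)_j=a_{j-1},\quad (Fa)_j=pa_{j+1},\quad ([r]a)_j=r^{p^j}a_j,\quad (wa)_j=w^{(j)}a_j.
\end{equation}
Here $a_{-1}=0$, and $w^{(j)}$ is the $j$th ghost component of $w\in W(B)$.
\end{enumerate}

Suppose that a group $G$ acts on $B$. An \emph{action of $G$ on $\Fc$} is a family of strict isomorphisms $\psi_g\colon\Fc\to\Fc^g$ with $\psi_{gg'}=(\psi_{g'})^g\circ\psi_g$. Here the superscript $g$ means that $g$ is applied to the coefficients. Such an action passes along equivariant ring maps. It induces an additive action $ga=\psi_g^{-1}(a^g)$ on $\Cc(B)$, which commutes with $F$ and $V$ and satisfies $g[r]=[gr]g$.

If $B$ is torsion-free, then $\psi_g$ must be $\exp_{\Fc^g}\circ\log_\Fc$, and $G$ acts termwise on the sequences in (4). So $\Fc$ admits an action exactly when $g\ell$ is the sequence of a curve for every $g$, where $\ell$ is the sequence of $c$. It suffices to check this on generators of $G$.

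\subsection{An integrality criterion}
Let $B$ be torsion-free and let $\ell=(1,\ell_1,\ell_2,\ldots)$ be any sequence in $B\otimes\Q$. The formulas \eqref{eq:ops} define operators on all sequences, and every sequence has a unique expansion $\sum V^i[r_i]\ell$ with $r_i\in B\otimes\Q$. Define $v_i\in B\otimes\Q$ by $F\ell=\sum V^i[v_{i+1}]\ell$.

For $N\geq-1$, let $\Cc_N$ be the set of sequences for which $r_0,\ldots,r_N$ lie in $B$. This condition involves only the entries in positions $\leq N$. Note that $V\Cc_{N-1}\subseteq\Cc_N\subseteq\Cc_{N-1}$, and that $F\ell\in\Cc_N$ if and only if $v_1,\ldots,v_{N+1}\in B$.

\begin{lemma}\label{lem:trunc}
If $v_1,\ldots,v_N\in B$, then $\Cc_N$ is a $W(B)$-module. If moreover $\gamma$ is an automorphism of $B$ with $\gamma\ell\in\Cc_N$, then $\gamma\Cc_N\subseteq\Cc_N$.
\end{lemma}
\begin{proof}
The $p$-typical law over $B$ classified by $v_1,\ldots,v_N,0,0,\ldots$ has a logarithm that agrees with $\ell$ in positions $\leq N$. So $\Cc_N$ consists of the sequences that agree in those positions with a curve on this law. Since $W(B)$ acts termwise, the first claim follows from (3). For the second, a sequence in $\Cc_N$ agrees in positions $\leq N$ with a sum $\sum_{i\leq N}V^i[r_i]\ell$ with $r_i\in B$. Applying $\gamma$ gives $\sum_{i\leq N}V^i[\gamma r_i]\gamma\ell\in\Cc_N$.
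\end{proof}

\subsection{Lubin--Tate deformations}\label{sec:LT}
Let $R=W[\![y_1,\ldots,y_{h-1}]\!][x^{\pm1}]$ with $|y_i|=0$ and $|x|=-2$, and let $\Fc$ be a homogeneous $p$-typical law over $R$. Suppose that $v_h$ is a unit and that
\[I_h=(p,v_1,\ldots,v_{h-1})\]
is the maximal homogeneous ideal. By \cite[Proposition~1.1 and Theorem~3.1]{LT}, the law $\Fc$, rescaled by $x$ to have degree zero, is a universal deformation of its reduction $\Gamma$. Hence $R\cong\pi_*E(k,\Gamma)$. A continuous graded action of a group $G$ on $R$ and $\Fc$ is then the restriction of the Lubin--Tate action along a homomorphism $G\to\G(k,\Gamma)$. See \cite[Section~2]{BHSZ} for this translation, which does not depend on the prime.

The module $E_{-2}$ is the Lie algebra of the universal deformation. Write $\Eb_*=E_*/(p,\m^2)$. The following lemma is well known; compare \cite{DH}.

\begin{lemma}\label{lem:kappa}
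There is a $\G(k,\Gamma)$-equivariant $W$-linear map $\kappa\colon M\to\Eb_{-2}$ that lifts the projection $M\to\Lie\Gamma$ and induces an isomorphism $M/pM\cong\Eb_{-2}$.
\end{lemma}
\begin{proof}
The module $M$ is the value at $W$ of the covariant Dieudonn\'e crystal of $\Gamma$ \cite{MM}. Give the square-zero maximal ideal of the $k$-algebra $\Eb_0$ the trivial divided powers. The value of the crystal at $\Eb_0$ is $M\otimes_W\Eb_0$. It surjects naturally onto the Lie algebra $\Eb_{-2}$ of the universal deformation, and this defines $\kappa$.

By the Grothendieck--Messing theorem \cite[V.1.6]{Messing}, deformations of $\Gamma$ over a square-zero extension of $k$-algebras correspond to lifts of the quotient $M/pM\to\Lie\Gamma$. Thus $\operatorname{Spec}\Eb_0$ is the first order neighborhood of this quotient in the projective space of rank one quotients of $M/pM$, and $\Eb_{-2}$ is the space of sections of $\mathcal O(1)$ on it. These sections are exactly $M/pM$.
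\end{proof}

We also recall that $\End(\Gamma_{\bar k})$ is the maximal order in a central division algebra $D_h$ over $\Q_p$, of degree $h$ and invariant $1/h$. If $\phi\in\End(\Gamma)$ has leading term $aX^{p^r}$ with $a\neq0$, then $\phi M=V^rM$, and $M/V^rM$ has length $r$.

\section{An equivariant formal group law and its recursion formula}\label{sec:formulas}
In this section, we prove Theorem~\ref{thm:fgl}. Put $\delta=\gamma-1$. The cyclotomic polynomial $T$ is Eisenstein in $\delta$ with constant term $p$. We can therefore fix a polynomial $\eta\in\Z_{(p)}[\delta]$, with constant term congruent to $-1$ modulo $p$, such that
\begin{equation}\label{eq:eta}
p\equiv\eta\,\delta^e\pmod T.
\end{equation}
We also set $\theta=1+\gamma+\cdots+\gamma^{p^{n-1}-1}$, so that $\theta\delta=\sigma-1$.

\subsection{The correction terms}
Let $Y=\Z_{(p)}[t,\sigma t,\ldots,\sigma^{p-1}t]$ be the polynomial ring on a free $C_p$-orbit, and let $\overline Y=Y/(Tt)$. Grade both by polynomial degree. There are exact sequences
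\begin{equation}\label{eq:koszul}
0\longrightarrow Y_{j-1}\xrightarrow{\ Tt\ }Y_j\longrightarrow\overline Y_j\longrightarrow0.
\end{equation}
Each $Y_j$ is a permutation module, and it is free unless $p$ divides $j$. If $p$ divides $j$, then $H^1(C_p;Y_j)$ and $H^2(C_p;Y_{j-1})$ both vanish, so
\begin{equation}\label{eq:vanish}
H^1(C_p;\overline Y_j)=0.
\end{equation}

\begin{lemma}\label{lem:witt}
There is a Witt vector $\mathbf z(t)\in W(\overline Y)$, whose $r$th component lies in $\overline Y_{p^{r+1}}$, such that
\[[t^p]+\sigma^{-1}\mathbf z(t)-\mathbf z(t)\]
is fixed by $\sigma$.
\end{lemma}
\begin{proof}
Let $U\subseteq W(\overline Y)$ be the subgroup of vectors whose $r$th component lies in $\overline Y_{p^{r+1}}$ for all $r$. It is complete for the filtration by powers of $V$, and the filtration quotients are the $C_p$-modules $\overline Y_{p^{r+1}}$. By \eqref{eq:vanish} and successive approximation, every element of $U$ killed by $T$ lies in $(1-\sigma^{-1})U$.

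The Witt vector $T[t]=\sum_j[\sigma^jt]$ has zeroth component $Tt=0$. Hence $T[t]=V\mathbf y$ for some $\sigma$-invariant $\mathbf y\in U$. Applying the Frobenius gives $T[t^p]=p\mathbf y=T\mathbf y$. Therefore $[t^p]-\mathbf y=(1-\sigma^{-1})\mathbf z(t)$ for some $\mathbf z(t)\in U$.
\end{proof}

Fix such a vector, and for $j\geq1$ let $z_j(t)\in\overline Y_{p^j}$ be its $(j-1)$st ghost component. Then
\begin{equation}\label{eq:invariant}
t^{p^j}+\sigma^{-1}z_j(t)-z_j(t)\quad\text{is fixed by }\sigma.
\end{equation}
For $p=2$ we may take $\mathbf z(t)=0$. For $p=3$ we may take $z_1(t)=t(\sigma t)^2$.

\subsection{The logarithm}
\begin{proposition}\label{prop:exist}
The recursion \eqref{eq:recursion} has a unique solution with $T\ell_r=0$ for all $r\geq1$. The element $\ell_r$ is homogeneous of degree $2(p^r-1)$.
\end{proposition}
\begin{proof}
The kernel of $T$ on $\Rn\otimes\Q$ is a vector space over $\Q(\zeta_{p^n})$, so $\delta$ is bijective on it. By induction on $r$, it suffices to check that $T$ kills the right side of \eqref{eq:recursion}, which is homogeneous of the stated degree. We have $Tt_r=0$. For $1\leq j<r$, write $t=t_{r-j}$ and $z=z_j(t)$. Since $T(z\cdot\sigma\ell_j)=T(\sigma^{-1}z\cdot\ell_j)$, we get from \eqref{eq:invariant} that
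\begin{align*}
T\big(t^{p^j}\ell_j+z\cdot(\sigma-1)\ell_j\big)&=T\big((t^{p^j}+\sigma^{-1}z-z)\,\ell_j\big)\\
&=(t^{p^j}+\sigma^{-1}z-z)\,T\ell_j=0.\qedhere
\end{align*}
\end{proof}

Let $\ell=(1,\ell_1,\ell_2,\ldots)$, and let $d$ be the sequence with entries $d_j=\delta\ell_{j+1}$. By \eqref{eq:ops}, the definition of $d$, the recursion \eqref{eq:recursion} and the relation \eqref{eq:eta} say, respectively, that
\begin{align}
\gamma\ell&=\ell+Vd,\label{eq:S1}\\
d&=\sum_{i\geq1}V^{i-1}\Big([t_i]\ell+V\big(\mathbf z(t_i)\cdot\theta d\big)\Big),\label{eq:S2}\\
F\ell&=\eta\,\delta^{e-1}d.\label{eq:S3}
\end{align}

\begin{proposition}\label{prop:integral}
The law $\Fc$ is defined over $\Rn$ and admits an action of $\Cpn$. The sequence $d$ is the sequence of a curve on $\Fc$.
\end{proposition}
\begin{proof}
We show by induction on $N\geq0$ that $v_1,\ldots,v_N\in\Rn$ and $d\in\Cc_{N-1}$. For $N=0$ there is nothing to prove.

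Assume the claim for $N$. By \eqref{eq:S1} and the first part of Lemma~\ref{lem:trunc}, we have $\gamma\ell\in\Cc_N$. The lemma then shows that $\Cc_N$ and $\Cc_{N-1}$ are stable under both $W(\Rn)$ and $\Z_{(p)}[\Cpn]$. In particular $\mathbf z(t_i)\cdot\theta d\in\Cc_{N-1}$, so each summand of \eqref{eq:S2} lies in $\Cc_N$. Only finitely many summands affect positions $\leq N$, and so $d\in\Cc_N$. Now \eqref{eq:S3} gives $F\ell\in\Cc_N$, which means that $v_{N+1}\in\Rn$. This completes the induction.

Thus $\Fc$ is integral and $d$ is a curve. By \eqref{eq:S1}, so is $\gamma\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fgl}]
Only the last assertion remains. The ring $\pi_*BP^{\wedge e}$ classifies chains of $e$ $p$-typical laws joined by strict isomorphisms. It is polynomial on the classes $v_r$ of the first law and the coefficients of the $e-1$ isomorphisms.

Modulo decomposables, $\delta\ell_r\equiv t_r$ and $v_r\equiv p\ell_r$. So the generators of degree $2(p^r-1)$ map, up to sign and decomposables, to
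\[\eta\delta^{e-1}t_r,\quad t_r,\quad \gamma t_r,\quad\ldots,\quad\gamma^{e-2}t_r.\]
These form a basis of $\Z_{(p)}[\zeta_{p^n}]t_r$, because $\eta\delta^{e-1}\equiv-\delta^{e-1}$ modulo $(p,T)$. A map of connected graded polynomial rings that is bijective on indecomposables is an isomorphism.
\end{proof}

\section{Universal deformations with group actions}\label{sec:def}
In this section, we prove Theorem~\ref{thm:model}. As in \cite{BHSZ}, the main point is the equality $I_h=\m$. We prove it by a first order calculation with curves.

\subsection{Leading terms}
Let $\Rn\to B$ be any $\Cpn$-equivariant ring map. The identities \eqref{eq:S1}--\eqref{eq:S3} hold in $\Cc(B)$, with $c$ in place of $\ell$. We record two consequences. First, \eqref{eq:S1} gives
\begin{equation}\label{eq:delta}
\delta\Big(\sum_lV^l[r_l]c\Big)=\sum_lV^l\Big([\gamma r_l]c-[r_l]c+V[\gamma r_l^p]d\Big).
\end{equation}
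Second, if $t_l$ vanishes in $B$, then so do its conjugates, and hence so does $\mathbf z(t_l)$. By \eqref{eq:S2},
\begin{equation}\label{eq:lead}
t_1=\cdots=t_{i-1}=0\text{ in }B\quad\Longrightarrow\quad d\equiv V^{i-1}[t_i]c\pmod{V^i}.
\end{equation}

We apply these to quotients of $R=R(k,m)$. Note that $R$ is obtained by inverting $x_m$ over a power series ring over $W$. Its $h-1$ variables are
\[\gamma^jx_i/x_m\quad(i<m,\ 0\leq j<e),\qquad \gamma^jx_m/x_m-1\quad(0<j<e).\]
The group $\Cpn$ acts trivially on $K=R/\m=k[x_m^{\pm1}]$. In $K$, the element $t_m$ is a unit and $t_i=0$ for $i\neq m$. Put $\epsilon_s=1+p^m+\cdots+p^{(s-1)m}$.

\begin{proposition}\label{prop:height}
In $\Cc(K)$, for all $s\geq1$,
\[\eta\,\delta^{s-1}d\equiv V^{sm-1}[-t_m^{\epsilon_s}]c\pmod{V^{sm}}.\]
In particular, $I_h\subseteq\m$ and $v_h\equiv-t_m^{\epsilon_e}\pmod\m$, so $\Fc$ has height $h$ over $K$.
\end{proposition}
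\begin{proof}
By \eqref{eq:lead}, $d\equiv V^{m-1}[t_m]c$ modulo $V^m$. By \eqref{eq:delta}, a curve congruent to $V^j[r]c$ modulo $V^{j+1}$ is sent by $\delta$ to a curve congruent to $V^{j+m}[r^{p^m}t_m]c$ modulo $V^{j+m+1}$. It follows that $\eta$ multiplies leading coefficients by $-1$, and the formula follows by induction on $s$. For the last statement, take $s=e$ and use \eqref{eq:S3}.
\end{proof}

\subsection{The maximal ideal}
\begin{proposition}\label{prop:Ih}
In $R(k,m)$ we have $I_h=\m$.
\end{proposition}
\begin{proof}
The ideal $I_h$ is invariant, since it depends only on the isomorphism class of $\Fc$. The operator $\delta$ is nilpotent on the $\F_p$-vector space $\m/(I_h+\m^2)$. By Nakayama's lemma, it therefore suffices to show that $\m$ equals
\[\mathfrak a=I_h+\m^2+\delta\m.\]
This is an invariant ideal, because $\delta R\subseteq\m$. Let $B=R/\mathfrak a$ and $\n=\m/\mathfrak a$. In $B$ we have
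\[p=v_1=\cdots=v_{h-1}=0,\qquad\n^2=0,\qquad\delta\n=0.\]
The ideal $\n$ is generated by $x_1,\ldots,x_{m-1}$ and $\delta x_m$. We show that these vanish.

Suppose first that $e=1$, so that $p=2$ and $n=1$. Then $\delta x_m=-2x_m=0$ and $Fc=-d$. If $i<m$ is minimal with $x_i\neq0$, then \eqref{eq:lead} gives $v_i=-t_i\neq0$, a contradiction.

Now let $e\geq2$. Set $j=(e-1)m-1$ and
\[b=\eta\,\delta^{e-2}d=\sum_lV^l[r_l]c\in\Cc(B),\]
so that $Fc=\delta b$. By Proposition~\ref{prop:height}, we have $r_l\in\n$ for $l<j$, and $r_j\equiv-t_m^{\epsilon_{e-1}}$ modulo $\n$. An element $r\in\n$ satisfies $\gamma r=r$ and $r^p=0$. So the terms with $l<j$ contribute nothing to \eqref{eq:delta}, and
\begin{equation}\label{eq:Fc}
Fc=\sum_{l\geq j}V^l\Big([\gamma r_l]c-[r_l]c+V[\gamma r_l^p]d\Big).
\end{equation}

Reducing \eqref{eq:Fc} modulo $V^{j+1}$ gives $\delta r_j=v_{j+1}$, which is zero because $j+1<h$. Since $\epsilon_{e-1}\equiv1$ modulo $p$, we have
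\[0=\delta r_j=-t_m^{\epsilon_{e-1}-1}\,\delta t_m,\]
and so $\delta t_m=0$. Each factor $\sigma^lx_m$ of $\nu$ is moved by $\gamma$ by the same element $\delta x_m\in\n$. Hence $\delta\nu=p\,x_m^{p-1}\delta x_m=0$, and $\delta t_m=\nu^{-p^{m-1}}\delta x_m$. We conclude that $\delta x_m=0$.

The ring $B$ is generated by $k$, $x_m^{\pm1}$ and $\n$, so $\gamma$ acts trivially on $B$. Equation~\eqref{eq:Fc} becomes $Fc=\sum_{l\geq j}V^{l+1}[r_l^p]d$. Suppose that $i<m$ is minimal with $x_i\neq0$. By \eqref{eq:lead},
\[Fc\equiv V^{j+i}[r_j^{p^i}t_i]c\pmod{V^{j+i+1}}.\]
Since $r_j$ is a unit, $v_{j+i+1}\neq0$. This is impossible, as $j+i+1=(e-1)m+i<h$. Thus $\n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Propositions~\ref{prop:height} and \ref{prop:Ih} verify the hypotheses of Section~\ref{sec:LT}. The law $\Gamma_h$ is obtained from the law over $K$ by setting $x_m=1$, so it is defined over $\F_p$.

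The group $\Cpn$ acts on $\Fc$ by Proposition~\ref{prop:integral}. An element $\xi\in k^\times[q]$ multiplies each conjugate of $x_i$ by $\xi^{p^i}$, and each conjugate of $\nu$ by $\xi^p$. So it fixes the image of \eqref{eq:special} pointwise, as does $\Aut(k)$. We let these elements act on $\Fc$ with $\psi(X)=X$. They fix $\psi_\gamma$, so we obtain an action of $G(k,m)$ on $\Fc$. The resulting homomorphism to $\G(k,\Gamma_h)$ is injective, since the action on $R(k,m)$ is faithful.
\end{proof}

\section{Linear models for finite subgroups}\label{sec:finite}
In this section, $(k,\Gamma)$ is arbitrary and $E=E(k,\Gamma)$. We reduce the existence of \eqref{eq:lin} to a statement about one element of order $p$.

\subsection{Elements of trace zero}
Trace-zero generators are also central to the known cases \cite{Nave,OAI}. Theorem~\ref{thm:model} supplies them at all heights.

\begin{proposition}\label{prop:tracezero}
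Let $\sigma\in\bS(k,\Gamma)$ have order $p$, and let $T=1+\sigma+\cdots+\sigma^{p-1}$. Every element of $\Eb_{-2}$ lifts to an element of $E_{-2}$ that is killed by $T$.
\end{proposition}
\begin{proof}
The subfield $\Q_p(\sigma)\subseteq D_h$ has degree $p-1$, so $h=m(p-1)$ for some $m$. The claim holds for the model $R(k,m)$ with $n=1$, since there $\Eb_{-2}$ is spanned by the elements $\sigma^jx_i$.

Suppose that $k$ is algebraically closed. Then $\Gamma\cong\Gamma_h$, and it suffices to see that all elements of order $p$ in $\bS(k,\Gamma)$ are conjugate. They are conjugate in $D_h^\times$ by the Skolem--Noether theorem. The centralizer of $\sigma$ is a central division algebra of degree $m$ over $\Q_p(\zeta_p)$. Its ramification index over $\Q_p$ is $m(p-1)=h$, so it contains a uniformizer of $D_h$. The conjugating element can therefore be chosen to be a unit.

For general $k$, let $E'=E(\bar k,\Gamma_{\bar k})$, so that $E'_*=W(\bar k)[\![u_1,\ldots,u_{h-1}]\!][u^{\pm1}]$. Lifting a $k$-basis of $\bar k$ that contains $1$ exhibits $W(\bar k)$ as a completed free $W$-module. This gives a $W$-linear retraction $W(\bar k)\to W$. Applying it to coefficients defines a continuous $E_*$-linear retraction $\lambda\colon E'_*\to E_*$. It commutes with $\sigma$ on the dense submodule $W(\bar k)\otimes_WE_*$, and hence everywhere. Given $y\in E_{-2}$, choose $y'\in E'_{-2}$ with $Ty'=0$ and $y'-y\in(p,\m^2)E'_*$. Then $\lambda(y')$ is the required lift.
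\end{proof}

\subsection{The linearization}
Let $G\subseteq\G(k,\Gamma)$ be finite, let $G_0=G\cap\bS(k,\Gamma)$, and let $P\subseteq G_0$ be the kernel of the action on $\Lie\Gamma$. The strict automorphisms of $\Gamma$ form a pro-$p$ group. So $P$ is a $p$-group, and $G_0/P\subseteq k^\times$ is cyclic of order prime to $p$. As $P$ lies in a division ring, its abelian subgroups are cyclic. Hence $P$ is cyclic or generalized quaternion, and it is cyclic exactly when $G_0$ does not contain $Q_8$. See \cite{Hewett} for the full classification.

\begin{theorem}\label{thm:lift}
If $P$ is cyclic, then $\kappa$ lifts to a $G$-equivariant $W$-linear map $s\colon M\to E_{-2}$. Any such lift induces an isomorphism \eqref{eq:lin}.
\end{theorem}
\begin{proof}
We first find a $P$-equivariant lift $s_0$. If $P$ is trivial, any lift will do. Otherwise $P=\Cpn$ with $n\geq1$. The element $T$ is zero in $\End(\Gamma)$, since this ring has no zero divisors and $(\sigma-1)T=0$. So $M$ is a torsion-free, hence free, module over the discrete valuation ring $W[\Cpn]/(T)=W[\zeta_{p^n}]$. Choose a basis $b_1,\ldots,b_m$. By Proposition~\ref{prop:tracezero}, each $\kappa(b_i)$ has a lift that is killed by $T$. Sending $b_i$ to this lift defines $s_0$.

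The index $[G_0:P]$ is a unit in $W$, and $G/G_0$ acts faithfully on $k$. Hence there is an element $w\in W$ with $\sum_{g\in G/P}g(w)=1$. The map
\[s=\sum_{g\in G/P}g(w)\cdot g\,s_0\,g^{-1}\]
is $W$-linear and $G$-equivariant. It lifts $\kappa$, because $\kappa$ is equivariant.

Finally, choose a $W$-basis $x,y_1,\ldots,y_{h-1}$ of $M$ with $y_i\in VM$. The left side of \eqref{eq:lin} is $W[\![y_1/x,\ldots,y_{h-1}/x]\!][x^{\pm1}]$. By Lemma~\ref{lem:kappa}, $s(x)$ is a unit, and the elements $s(y_i)/s(x)$ form a basis of the maximal ideal of $\Eb_0$. So the induced map to $E_*$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formulas}]
We only need to describe $M$. Since $C$ has order prime to $p$, there is an element $y_0\in M\smallsetminus VM$ on which $C$ acts by $\chi$. Let $y_i=V^iy_0$. The operator $V$ commutes with $G$ and is semilinear for the inverse of the Frobenius of $W$. So $\tau y_i=\chi(\tau)^{p^{-i}}y_i$.

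By \eqref{eq:eta}, $h=em$ and $\delta M=V^mM$ for some $m$. Hence $y_0,\ldots,y_{m-1}$ is a basis of $M$ over $W[\zeta_{p^n}]$. The submodule $VM$ is generated over this ring by $\delta y_0,y_1,\ldots,y_{m-1}$. Now apply Theorem~\ref{thm:lift}.
\end{proof}

\subsection{Tate cohomology}
\begin{proof}[Proof of Corollary~\ref{cor:tate}]
By Corollary~\ref{cor:formulas}, we may replace $E_*$ by $R(k,m)$ with $n=1$. Let $\bar\rho=W[C_p]/(T)$, let $S=\Sym_W(\bar\rho)$, and let $\nu\in S$ be the product of the conjugates of the generator. The multiplication map
\[W[\nu]\otimes(W\oplus\bar\rho)\longrightarrow S\]
is an isomorphism on Tate cohomology. This follows from \eqref{eq:koszul}, since $Y$ is the direct sum of a free module and the span of the powers of $\nu$. In degree $j=pr+1$, one compares \eqref{eq:koszul} with $\nu^r$ times the same sequence for $j=1$. The multiplication map is also injective modulo $p$. Its cokernel is thus a cohomologically trivial lattice in each degree, and so is free over $W[C_p]$.

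Up to free summands, $S^{\otimes m}$ is therefore $W[\nu_1,\ldots,\nu_m]\otimes(W\oplus\bar\rho)^{\otimes m}$. Since $\bar\rho$ is isomorphic to the augmentation ideal, cup product with a generator of $H^1(C_p;\bar\rho)$ is an isomorphism
\[\widehat H^*(C_p;N)\cong\widehat H^{*+1}(C_p;\bar\rho\otimes N)\]
for every lattice $N$. Let $a_i$ be this generator in the $i$th factor. It squares to zero because $p$ is odd. We obtain
\[\widehat H^*(C_p;S^{\otimes m})=k[\nu_1,\ldots,\nu_m,\beta^{\pm1}]\otimes\Lambda(a_1,\ldots,a_m).\]

Now let $L=S^{\otimes m}[\nu_m^{-1}]$, $\nu=\nu_m$ and $w_i=\nu_i/\nu_m$. Each homogeneous part of $L$ is finite over the Noetherian ring $L_0^{C_p}$. The invariant ideal $\m\cap L_0$ is the only prime over $\mathfrak q=\m\cap L_0^{C_p}$. So completion at $\m$ agrees with $\mathfrak q$-adic completion, which is exact and commutes with Tate cohomology. The image of $\mathfrak q$ in $\widehat H^0(C_p;L_0)$ is $(w_1,\ldots,w_{m-1})$ up to nilpotents, and the result follows.
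\end{proof}

\section{The quaternion group}\label{sec:Q8}
In this section, $p=2$ and $Q_8\subseteq\bS(k,\Gamma)$. We prove Theorem~\ref{thm:Q8} and complete the proof of Theorem~\ref{thm:main}. The idea is that the fixed locus of a linear action is smooth, whereas the fixed locus of $Q_8$ misses too many height strata to be smooth.

\subsection{The fixed locus}
We begin with a standard fact; see \cite{Hewett}.

\begin{lemma}\label{lem:2mod4}
Suppose that $Q_8$ acts on a formal group law of finite height $h'$ over a field of characteristic $2$, and that its central involution acts by $[-1]$. Then $h'\equiv2\pmod4$.
\end{lemma}
\begin{proof}
The action embeds the quaternion division algebra $\mathbb H$ over $\Q_2$ in $D_{h'}$. So $D_{h'}\cong\mathbb H\otimes D'$ with $D'$ central of degree $h'/2$. If $h'/2$ were even, it would annihilate the Brauer class of $D_{h'}$, which has order $h'$.
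\end{proof}

In particular, $h=2f$ with $f$ odd. An element $g\in Q_8$ of order $4$ satisfies $(g-1)^2=-2g$, so
\begin{equation}\label{eq:gM}
(g-1)M=V^fM,\qquad 2M=V^{2f}M.
\end{equation}
The group $Q_8$ acts trivially on $K=E_*/\m$, since $k^\times$ has no $2$-torsion. Hence $J\subseteq\m$.

\begin{proposition}\label{prop:fixed}
The ring $(E_*/J)_0$ has embedding dimension $f-1$ and Krull dimension at most $(f-1)/2$.
\end{proposition}
\begin{proof}
The $k$-algebra $\Eb_*$ is generated by $\Eb_{-2}$ and the inverse of a unit in $\Eb_{-2}$. So the image of $J$ in $\Eb_*$ is generated by the subspaces $(g-1)\Eb_{-2}$, which are killed by $\m$. By Lemma~\ref{lem:kappa} and \eqref{eq:gM},
\[(\Eb_*/J)_{-2}\cong M/V^fM.\]
This has dimension $f$. So does $(\Eb_*/J)_0$, and the embedding dimension is $f-1$.

Let $\mathfrak p$ be a prime of $(E_*/J)_0$. As $Q_8$ acts trivially on $E_*/J$, the series $\psi_g$ are automorphisms of the formal group law over this ring. The central involution acts by $[-1]$. The law over the residue field of $\mathfrak p$ has height $h'\leq h$, and $h'\equiv2\pmod4$ by Lemma~\ref{lem:2mod4}.

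Normalize the $v_i$ to have degree zero. If $\mathfrak p$ contains $v_2,v_6,\ldots,v_{h-4}$, then $h'=h$, and so $\mathfrak p$ is the maximal ideal. These $(f-1)/2$ elements thus generate an ideal whose radical is maximal. Krull's height theorem gives the bound.
\end{proof}

\subsection{Nonexistence of linear models}
Let $\Omega$ be the module of continuous differentials of $E_*$ over $W$, tensored down to $K$. It is free over $K$ on $\mathrm du_1,\ldots,\mathrm du_{h-1},\mathrm du$.

\begin{definition}\label{def:linear}
A \emph{linear model} of $E_*$ for a group $G$ is a $G$-stable $W$-submodule $N\subseteq E_*$ with a basis of $h$ homogeneous elements whose differentials form a basis of $\Omega$.
\end{definition}

An isomorphism \eqref{eq:lin} gives a linear model. So do the generators of \cite[Theorem~1.5]{BHSZ}, which lie in several different degrees.

\begin{proposition}\label{prop:regular}
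If $E_*$ has a linear model $N$ for $Q_8$, then $(E_*/J)_0$ is regular.
\end{proposition}
\begin{proof}
Choose homogeneous elements $y_1,\ldots,y_r$ of $\sum_g(g-1)N$ that give a basis of the image of this submodule in $N/2N$. Let $J'=(2,y_1,\ldots,y_r)\subseteq J$. For $g\in Q_8$, the map
\[E_*\longrightarrow J/(J'+\m J),\qquad y\longmapsto gy-y\]
is a $W$-linear derivation, because $g$ acts trivially on $K$. It kills $\m^2$, so it factors through $\Omega$. It vanishes on $N$, and hence is zero. Therefore $J=J'+\m J$, and $J=J'$ by Nakayama's lemma.

The $y_i$ lie in $\m$ and have independent differentials, so they are independent in $\m/(2,\m^2)$. After multiplication by powers of $u$, they form part of a regular system of parameters of $E_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q8}]
The two dimension statements are Proposition~\ref{prop:fixed}. If $h>2$, then $(f-1)/2<f-1$, so $(E_*/J)_0$ is not regular. By Proposition~\ref{prop:regular}, there is no linear model.
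\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G\cap\bS(k,\Gamma)$ does not contain $Q_8$, apply Theorem~\ref{thm:lift}. If it does, then $p=2$, and Theorem~\ref{thm:Q8} rules out \eqref{eq:lin} for $h>2$. It remains to treat $h=2$.

In this case $E_0/2=k[\![u_1]\!]$, and $v_1\in E_2/2$ is an invariant element of $u_1$-adic valuation $1$. We claim that $Q_8/\{\pm1\}$ acts faithfully on $k[\![u_1]\!]$. If an element $g$ of order $4$ acted trivially, it would act trivially on all of $E_*/2$, since it fixes $v_1$. It would then give an automorphism of order $4$ of a height one law over $k(\!(u_1)\!)$, but $\Z_2^\times$ has no such element. This proves the claim. It follows that $k(\!(u_1)\!)$ is totally ramified of degree $4$ over its fixed field. So every nonzero invariant of $k[\![u_1]\!]$ has valuation divisible by $4$.

Suppose that \eqref{eq:lin} exists, and let $y\in E_{-2}/2$ be the image of an element of $VM\smallsetminus V^2M$. Since $I$ corresponds to $\m$, the element $y$ has valuation $1$. By \eqref{eq:gM}, $(g-1)VM\subseteq2M$ for all $g\in Q_8$, so $y$ is invariant. Then $v_1y\in k[\![u_1]\!]$ is an invariant of valuation $2$, a contradiction.
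\end{proof}

\begin{remark}
The hypothesis $h>2$ in Theorem~\ref{thm:Q8} is needed. At height $2$, modular forms of level $3$ and weight $1$ provide a linear model in degree $+2$; see \cite{Sto}. The preceding proof shows only that there is none given by the Dieudonn\'e module in degree $-2$.
\end{remark}

\end{document}
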